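# Simplex partitions are optimal at small correlation, and Frieze–Jerrum is optimal for large k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Standard Simplex Conjecture for every number $k\ge3$ of parts, in a dimension-free interval of correlations around zero, with uniqueness and robustness. For large $k$ the interval contains $[-\frac1{k-1},0]$. Consequently the Frieze–Jerrum algorithm for Max-$k$-Cut is optimal for all large $k$, under the Unique Games Conjecture. The main tool is a sharp inequality of Borell type for vector-valued functions, valid at every noise level.

## 1. Introduction

Let $X,Y$ be standard Gaussian vectors in $\mathbb R^n$ with $\mathbb EX_iY_j=\rho\delta_{ij}$. A *$k$-partition* is a measurable map $f$ from $\mathbb R^n$ to the probability simplex $\Delta_k$. Ordinary partitions take values in $\{e_1,\dots,e_k\}$. We call $f$ *balanced* if $\mathbb Ef=v^*:=(\frac1k,\dots,\frac1k)$. Its noise stability is
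$$S_\rho(f)=\mathbb E\langle f(X),f(Y)\rangle .$$
A *standard simplex partition* assigns each point to the nearest vertex of a centered regular simplex with $k$ vertices. Write $S^*_\rho$ for its stability.

For $k=2$, half-spaces are optimal by Borell's theorem [Bo]. Mossel and Neeman [MN] proved uniqueness and robustness, and Eldan [El] sharpened the robustness bound. The central problem for $k\ge3$ is the following.

**Standard Simplex Conjecture** (Isaksson–Mossel [IM]). *If $\rho<0$, then $S_\rho(f)\ge S_\rho^*$ for every $f$. If $\rho>0$, then $S_\rho(f)\le S_\rho^*$ for every balanced $f$.*

For $\rho\ge-\frac1{k-1}$ it is equivalent to the Plurality is Stablest conjecture [KKMO, IM].

**Previous results.**

- For $k=3$, Heilman and Tarter [HT] treated small correlations. Heilman [H1] reached $-\frac12\le\rho\le\frac25$ and deduced sharp hardness for Max-3-Cut.
- For $k\ge4$ the conjecture is open [H1, H2]. To my knowledge it was not known for any $k\ge4$ and any $0<|\rho|<1$. The bounds of [KKMO] at $\rho=-\frac1{k-1}$ are sharp only asymptotically as $k\to\infty$.
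- The limit $\rho\to1$ is covered by the Gaussian multi-bubble theorem of Milman and Neeman [MiN].
- The volume constraint is delicate. For unequal volumes, shifted simplices are not optimal [HMN]. With no constraint, the coefficient of $\rho$ in $S_\rho$ is maximized by three planar sectors for every $k\ge3$ [O1, H2].

### Results

**Theorem 1.** *There is an absolute constant $c>0$ such that the following holds for all $k\ge3$, all $n$, and all $k$-partitions $f$ of $\mathbb R^n$.*

*(a) If $-c\,(k\log^3k)^{-1/2}\le\rho<0$, then $S_\rho(f)\ge S^*_\rho$.*

*(b) If $0<\rho\le c\,(k\log^2k)^{-1}$ and $f$ is balanced, then $S_\rho(f)\le S^*_\rho$.*

*Equality holds only for standard simplex partitions, up to null sets. In both ranges, if $f$ is balanced and $n\ge k$, some standard simplex partition $f^*$ satisfies*
$$|S_\rho(f)-S_\rho^*|\ge c\,|\rho|\,k^{-3}\big(\mathbb E\|f(X)-f^*(X)\|_1\big)^2 .$$

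The approximation ratio of the Frieze–Jerrum algorithm [FJ] is
$$\alpha_k=\inf_{-1/(k-1)\le\rho<1}\ \frac k{k-1}\cdot\frac{1-S_\rho^*}{1-\rho}.$$

**Corollary 2.** *There is an absolute constant $k_0$ such that, for every $k\ge k_0$, the Plurality is Stablest conjecture holds on its entire negative range $-\frac1{k-1}\le\rho\le0$. Under the Unique Games Conjecture, for every $k\ge k_0$ and $\varepsilon>0$ it is NP-hard to approximate Max-$k$-Cut within $\alpha_k+\varepsilon$.*

A proof of the Unique Games Conjecture has been announced in [O2]. The present paper does not settle the remaining correlations, or Max-$k$-Cut for $4\le k<k_0$. I have not computed $k_0$.

The main tool holds for all volumes and all noise levels. For a probability measure $\mu$ on $\mathbb R^r$ with finite second moment, put
$$\mathcal I(\mu)=\sup\mathbb E\langle V,G\rangle ,$$
where the supremum is over couplings of $V\sim\mu$ with a standard Gaussian $G$. For points $U=(u_1,\dots,u_k)$ and $v\in\Delta_k$, put $I_U(v)=\mathcal I(\sum v_i\delta_{u_i})$. For two points at distance one, $I_U$ is the Gaussian isoperimetric profile.

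**Theorem 3.** *(a) For every $F\in L^2(\gamma_n;\mathbb R^r)$ and $0\le\rho<1$,*
$$\mathbb E\,\mathcal I\big(\mathrm{Law}(F(Y)\mid X)\big)\ \ge\ \sqrt{1-\rho^2}\;\mathcal I\big(\mathrm{Law}\,F(Y)\big).$$
*Equality holds when $n=r$ and $F$ is the gradient of a convex function.*

*(b) Let $\Omega_1,\dots,\Omega_k$ partition $\mathbb R^n$ into sets of finite Gaussian perimeter and Gaussian measures $v_i$. Let $A_{ij}$ be the Gaussian area of the interface between $\Omega_i$ and $\Omega_j$. Then, for every $U$,*
$$\sum_{i<j}|u_i-u_j|\,A_{ij}\ \ge\ I_U(v).$$

Part (b) is sharp, by (2.3) below. When $U$ is a regular simplex it is the inequality of [MiN]. We will need it for arbitrary $U$.

### Tools and notation

We write $\gamma$ for standard Gaussian measure, $\varphi$ for its density, and $\Phi$ for the one-dimensional distribution function. Put $T_\rho f(x)=\mathbb Ef(\rho x+\sqrt{1-\rho^2}\,G)$. We use three external theorems.

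**(H) Hypercontractivity** [Ne]. For $0\le\tau\le1$, $\|T_{\sqrt\tau}u\|_2\le\|u\|_{1+\tau}$.

**(D) The Hörmander–Demailly estimate** [De]. Let $M$ be a complex $r$-manifold that admits a complete Kähler metric. Equip it with any Kähler metric and a smooth strictly plurisubharmonic weight $\phi$. Let $\mathcal A=[i\partial\bar\partial\phi,\Lambda]$ be the curvature operator on $(r,q)$-forms, $q\ge1$. If $g$ is a $\bar\partial$-closed $(r,q)$-form in $L^2(e^{-\phi})$, then $g=\bar\partial u$ for some $u$ with
$$\int|u|^2e^{-\phi}\le\int\langle\mathcal A^{-1}g,g\rangle e^{-\phi},$$
provided the right side is finite.

**(M) Mulgund's comparison** [Mu, Theorem 2.1]. Suppose a centered Gaussian vector in $\mathbb R^k$ has unit variances and covariance $\succeq\mathbf1\mathbf1^T/k$. Then its largest coordinate is stochastically dominated by the maximum of $k$ independent standard Gaussians.

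Applying $\bar\partial$-estimates to convex functions follows an idea of Berndtsson [Be]. The semigroup argument in Section 3 follows [BL, MN]. Variations of the Gram matrix of an affine partition at fixed volumes, and related facet inequalities, also appear in recent preprints on spherical and Euclidean multi-bubbles [P1, P2]. I claim no priority for that device.

## 2. Concavity of $I_U$ in the squared distances

The functional $\mathcal I$ is $1$-homogeneous and is unchanged by translations and isometric embeddings. It satisfies
$$|\mathcal I(\mathrm{Law}\,V)-\mathcal I(\mathrm{Law}\,V')|\le\sqrt r\,\|V-V'\|_2.\tag{2.1}$$
For convex $h$, the coupling $(\nabla h(G),G)$ is optimal, by Young's inequality.

In this section $r=k-1$, the points $u_i\in\mathbb R^r$ are affinely independent, and $v$ lies in the interior of $\Delta_k$. Define the smooth function
$$H(U,b)=\mathbb E\max_i\big(\langle u_i,G\rangle+b_i\big).$$
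Let $C_i$ be the cell on which index $i$ attains the maximum. Any two cells share a facet, and we let $\mu_{ij}$ be its surface measure. Put
$$d_{ij}=|u_i-u_j|,\qquad n_{ij}=(u_i-u_j)/d_{ij},\qquad A_{ij}=\int\varphi\,d\mu_{ij}>0 .$$

Vary $(u_i,b_i)$ linearly with velocity $(w_i,\beta_i)$, and put $\psi_i(x)=\langle w_i,x\rangle+\beta_i$. Then
$$\begin{aligned}
\dot H&=\sum_i\int_{C_i}\psi_i\,d\gamma=\sum_i\beta_i\gamma(C_i)+\sum_{i<j}A_{ij}\langle n_{ij},w_i-w_j\rangle,\\
\ddot H&=\sum_{i<j}\frac1{d_{ij}}\int(\psi_i-\psi_j)^2\varphi\,d\mu_{ij}.
\end{aligned}\tag{2.2}$$
The first line uses the divergence theorem. The second holds because each facet moves with normal speed $(\psi_i-\psi_j)/d_{ij}$.

In particular, $L=D_b^2H$ is the graph Laplacian with weights $A_{ij}/d_{ij}$. Modulo constant vectors, $H(U,b)-\langle b,v\rangle$ is strictly convex and coercive in $b$. Its minimizer depends smoothly on $(U,v)$ and satisfies $\gamma(C_i)=v_i$. At this minimizer,
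$$I_U(v)=\min_b\big[H(U,b)-\langle b,v\rangle\big]=\sum_{i<j}A_{ij}d_{ij},\qquad D_v^2I_U=-L^{-1}\ \text{ on }\mathbf1^\perp.\tag{2.3}$$

The value $I_U(v)$ depends on $U$ only through $s_{ij}=d_{ij}^2$. These parameters range over an open convex cone, a linear image of the cone of positive definite Gram matrices. By (2.2),
$$\partial I/\partial s_{ij}=A_{ij}/(2d_{ij}).\tag{2.4}$$

**Lemma 4.** *Let $h$ be smooth on $\mathbb R^r$ with $D^2h\succeq\varepsilon\,\mathrm{Id}$ for some $\varepsilon>0$. Let $w$ be a smooth vector field with bounded derivative. Put $\omega=Dw-Dw^T$ and*
$$\Theta=\sup_{B^T=-B}\big[\operatorname{tr}(B^T\omega)-\operatorname{tr}(B^TD^2h\,B)\big].$$
*Then there is a vector field $V$ such that $w-V$ is curl-free in the sense of distributions and*
$$\int\langle(D^2h)^{-1}V,V\rangle\,d\gamma\le\int\Theta\,d\gamma .$$

*Proof.* For $r=1$ take $V=0$. Otherwise let $M=\mathbb C^r/i\mathbb Z^r$, with coordinates $z=x+iy$. Its flat metric is complete. Apply (D) with the Kähler metric $i\sum h_{ab}(x)\,dz_a\wedge d\bar z_b$, the weight $\phi=|x|^2/2$, and the $(r,2)$-form
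$$g=\bar\partial\Big(dz\wedge\sum w_a(x)\,d\bar z_a\Big),\qquad dz=dz_1\wedge\dots\wedge dz_r.$$

At a given point, rotate so that $D^2h=\mathrm{diag}(\lambda_a)$. The coefficient of $dz\wedge d\bar z_a\wedge d\bar z_b$ in $g$ is $\pm\omega_{ab}/2$. The operator $\mathcal A$ multiplies this form by $\frac1{4\lambda_a}+\frac1{4\lambda_b}$. The factor $\det D^2h$ in the volume form cancels $|dz|^2$. Hence, up to one common normalizing constant,
$$\langle\mathcal A^{-1}g,g\rangle\,d\mathrm{vol}=\sum_{a<b}\frac{\omega_{ab}^2}{\lambda_a+\lambda_b}\,dx\,dy=\Theta\,dx\,dy,$$
$$\Big|dz\wedge\sum V_a\,d\bar z_a\Big|^2d\mathrm{vol}=\sum_a\frac{|V_a|^2}{\lambda_a}\,dx\,dy .$$
Average the solution given by (D) over $y$, and take real parts of its coefficients. This preserves the equation and does not increase the norm. For coefficients independent of $y$, the equation says that $V$ and $w$ have the same curl. ∎

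**Proposition 5.** *For fixed $v$, $I_U(v)$ is a concave function of $(s_{ij})$.*

*Proof.* Take $b$ to be the minimizer in (2.3). Fix velocities $w_i$, and put
$$K=\sum_{i<j}\frac{A_{ij}}{d_{ij}}|w_i-w_j|^2.$$
We claim that $\ddot H\le K$ for some choice of $\beta$.

Let $h=\max_i(\langle u_i,\cdot\rangle+b_i)$ and $w=\sum w_i1_{C_i}$. As distributions,
$$D^2h=\sum_{i<j}d_{ij}\,n_{ij}n_{ij}^T\,\mu_{ij},\qquad Dw=\sum_{i<j}(w_i-w_j)\,n_{ij}^T\,\mu_{ij}.$$
Let $\eta_\varepsilon$ be a compactly supported mollifier. Apply Lemma 4 to $h_\varepsilon=h*\eta_\varepsilon+\varepsilon|x|^2/2$ and $w*\eta_\varepsilon$, obtaining fields $V_\varepsilon$. For antisymmetric $B$, the expression defining $\Theta$ is at most
$$\sum_{i<j}(\mu_{ij}*\eta_\varepsilon)\Big(2\langle Bn_{ij},w_i-w_j\rangle-d_{ij}|Bn_{ij}|^2\Big)\le\sum_{i<j}(\mu_{ij}*\eta_\varepsilon)\frac{|w_i-w_j|^2}{d_{ij}} .$$
So $\int\Theta\,d\gamma\le K+o(1)$. By Cauchy–Schwarz, every continuous compactly supported field $\zeta$ satisfies
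$$\Big(\int\langle V_\varepsilon,\zeta\rangle\,d\gamma\Big)^2\le(K+o(1))\int\langle D^2h_\varepsilon\,\zeta,\zeta\rangle\,d\gamma .$$
Thus $V_\varepsilon$ is bounded in $L^1_{\rm loc}$. A subsequence converges weakly to a vector measure $V$ with
$$\Big(\int\varphi\,\zeta\cdot dV\Big)^2\le K\sum_{i<j}d_{ij}\int\langle\zeta,n_{ij}\rangle^2\varphi\,d\mu_{ij}.$$
By the Riesz representation theorem,
$$V=\sum_{i<j}\theta_{ij}n_{ij}\mu_{ij},\qquad\text{with}\quad \sum_{i<j}\frac1{d_{ij}}\int\theta_{ij}^2\varphi\,d\mu_{ij}\le K.$$

The measure $w-V$ is curl-free, so it is the gradient of some $\psi\in BV_{\rm loc}$. In the interior of $C_i$ this gradient is $w_i$. Hence $\psi=\psi_i:=\langle w_i,\cdot\rangle+\beta_i$ there, for some constant $\beta_i$. Comparing jumps across facets gives $\theta_{ij}=\psi_j-\psi_i$. The claim now follows from (2.2).

By (2.3), $I_{U+tw}(v)\le H(U+tw,b+t\beta)-\langle b+t\beta,v\rangle$, with equality at $t=0$. Therefore $\ddot I\le K$. On the other hand $\ddot s_{ij}=2|w_i-w_j|^2$, so (2.4) gives
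$$\ddot I=D_s^2I(\dot s,\dot s)+K.$$
Every direction $\dot s$ arises from some velocities $w_i$. Hence $D_s^2I\preceq0$. ∎

## 3. Proof of Theorem 3

For a $k$-partition $f$, let $Z=\mathbb E f(X)X^T$. Its rows $z_i=\mathbb Ef_i(X)X$ sum to zero.

**Lemma 6.** *Let $U$, $v$ and $L$ be as in (2.3). If $\mathbb Ef=v$, then $\operatorname{tr}(Z^TL^{-1}Z)\le I_U(v)$.*

*Proof.* Let $u_i'$ be the rows of $U'=L^{-1}Z$, and put $T=\operatorname{tr}(Z^TL^{-1}Z)$. Given $X$, draw a label $J$ with law $f(X)$. Then $T=\mathbb E\langle u'_J,X\rangle\le I_{U'}(v)$. Proposition 5, extended to degenerate $U'$ by (2.1), gives
$$I_{U'}(v)\le I_U(v)+\sum_{i<j}\frac{A_{ij}}{2d_{ij}}\big(|u_i'-u_j'|^2-d_{ij}^2\big)=\tfrac12I_U(v)+\tfrac12T.\qquad∎$$

**Part (a).** Suppose first that $U$ is affinely independent and that $f$ takes values in a compact subset of the interior of $\Delta_k$. The partition $f(\rho x+\sqrt{1-\rho^2}\,\cdot)$ has mean $T_\rho f(x)$. Its moment matrix $Z_x$ satisfies $DT_\rho f(x)=\rho(1-\rho^2)^{-1/2}Z_x$. Let $L_x$ be the Laplacian at volumes $T_\rho f(x)$. Gaussian integration by parts, (2.3) and Lemma 6 give
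$$\frac d{d\rho}\mathbb EI_U(T_\rho f)=-\frac\rho{1-\rho^2}\,\mathbb E\operatorname{tr}\big(Z_X^TL_X^{-1}Z_X\big)\ge-\frac\rho{1-\rho^2}\,\mathbb EI_U(T_\rho f).$$
Integrating from $\rho=0$, we get
$$\mathbb EI_U(T_\rho f)\ge\sqrt{1-\rho^2}\,I_U(\mathbb Ef).$$
By continuity this holds for all $f$ and all $U$. That proves (a) when $F$ takes finitely many values, and (2.1) extends it to $L^2$.

Now let $F$ be the gradient of a convex function, and write $Y=\rho X+\sqrt{1-\rho^2}\,G$. Given $X$, the coupling $(F(Y),G)$ is optimal. So both sides of (a) equal $\mathbb E\langle F(Y),G\rangle=\sqrt{1-\rho^2}\,\mathbb E\langle F(Y),Y\rangle$.

**Part (b).** For a matrix $B$ we have $\mathcal I(\mathrm{Law}\,BG)=\|B\|_*$, the nuclear norm. For smooth Lipschitz $F$, divide (a) by $\sqrt{1-\rho^2}$ and let $\rho\to1$. By (2.1) and dominated convergence,
$$\mathbb E\|DF\|_*\ge\mathcal I(\mathrm{Law}\,F).\tag{3.1}$$
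Take $F=\sum u_i1_{\Omega_i}$. Its derivative is carried by the interfaces, where its density has rank one and norm $|u_i-u_j|$. Since $DT_\rho F=\rho T_\rho DF$, the triangle inequality gives $\mathbb E\|DT_\rho F\|_*\le\sum_{i<j}|u_i-u_j|A_{ij}$. Apply (3.1) to $T_\rho F$ and let $\rho\to1$. ∎

## 4. The first Hermite level

From now on $k\ge3$ and $\ell=\log k$. The symbols $\lesssim$, $\asymp$ and $C$ involve only absolute constants, and $\|\cdot\|$ on matrices is the Hilbert–Schmidt norm. Adding dummy variables, we assume $n\ge k$.

Let $f^{=d}$ be the degree-$d$ Hermite component of $f$, and put $W_d(f)=\mathbb E|f^{=d}|^2$. Then
$$S_\rho(f)=\sum_{d\ge0}\rho^dW_d(f),\qquad W_1(f)=\|Z\|^2 .$$
Let $\iota(x)=\arg\max_{i\le k}x_i$ and $f^*=e_\iota$. This is a standard simplex partition, and we write $W_d^*=W_d(f^*)$. Put
$$P=\mathrm{Id}_k-\mathbf1\mathbf1^T/k,\qquad e_i'=Pe_i,\qquad a=|e_i'|=\sqrt{1-1/k},$$
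$$m=\mathbb E\max_{i\le k}X_i\asymp\sqrt\ell,\qquad \sigma=\frac m{k-1}\asymp\frac{\sqrt\ell}k.$$

The shifted partition $f^*(\cdot+b)$ has volumes
$$p_i(b)=\int\varphi(t-b_i)\prod_{l\ne i}\Phi(t-b_l)\,dt .$$
Put $\lambda_{ij}(b)=-\partial_jp_i(b)$ for $i\ne j$. By Section 2 with $u_i=e_i$, the matrix $Dp$ is the Laplacian with weights $\lambda_{ij}$, and the interface areas are $\sqrt2\lambda_{ij}$. By (2.3), $\lambda_{ij}(0)=\sigma/k$. The moment matrix of $f^*$ is $Dp(0)$ padded with zeros, so
$$Z^*=\sigma[P\ \ 0],\qquad W_1^*=(k-1)\sigma^2=\sigma m.$$

**Lemma 7.** *Let $\|b\|_\infty\le\ell^{-1/2}$ and $1\le j\le4$. If the set $\{i,l_1,\dots,l_j\}$ has $q$ elements, then*
$$|\partial_{l_1}\cdots\partial_{l_j}p_i(b)|\lesssim\ell^{j/2}k^{-q}.$$
*In particular, the sum of these quantities over all $l_1,\dots,l_j$ is $\lesssim\ell^{j/2}/k$.*

*Proof.* The differentiated integrand is a product of $q$ shifted densities, $k-q$ shifted distribution functions, and a polynomial of degree $j+1-q$. Shifting $t$ by $\ell^{-1/2}$ bounds the integral by
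$$C\int(1+|t|)^{j+1-q}e^{10|t|/\sqrt\ell}\,\varphi^q\,\Phi^{k-q}\,dt .$$
The region $|t|>10\sqrt\ell$ contributes $O(k^{-5})$. Elsewhere $\varphi\lesssim\sqrt\ell\,(1-\Phi)$, so the contribution is at most
$$C\ell^{j/2}\int(1-\Phi)^{q-1}\Phi^{k-q}\varphi\,dt=C\ell^{j/2}\frac{(q-1)!\,(k-q)!}{k!}\lesssim\ell^{j/2}k^{-q}.$$
For each $q$ there are $O(k^{q-1})$ index tuples. ∎

**Lemma 8.** *There is an absolute $c_1\in(0,1)$ with the following property. If $k\|v-v^*\|_\infty\le c_1$, $p(b)=v$ and $\omega_{ij}=\lambda_{ij}(b)/\lambda_{ij}(0)$, then*
$$\sum_{i<j}(1-\omega_{ij})\ge0,\qquad\frac{\sigma^2}k\sum_{i<j}(1-\omega_{ij})^2\lesssim\ell\,|v-v^*|^2 .$$

*Proof.* By (2.3) with $u_i=e_i$,
$$2\sum_{i<j}\lambda_{ij}(b)=I_U(v)\le H(U,0)=m=2\sum_{i<j}\lambda_{ij}(0).$$
This is the first claim.

Normalize $\sum b_i=0$. For $\|b\|_\infty\le\ell^{-1/2}$, Lemma 7 gives
$$|1-\omega_{ij}|\lesssim\sqrt\ell\,\big(|b_i|+|b_j|+\|b\|_1/k\big).\tag{4.1}$$
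So there is an absolute $c_2\in(0,1)$ such that all $\omega_{ij}\ge\frac12$ on the box $\|b\|_\infty\le c_2\ell^{-1/2}$. On this box $p(b)-v^*=\bar Lb$, where $\bar L=\int_0^1Dp(tb)\,dt$ is a Laplacian with weights at least $\sigma/(2k)$. Examining the extreme coordinates of $b$, and then pairing with $b$, we get
$$\|b\|_\infty\le2\|p(b)-v^*\|_\infty/\sigma,\qquad|b|\le2|p(b)-v^*|/\sigma.$$
As the volumes move along the segment from $v^*$ to $v$, the vector $b$ moves continuously from $0$. If $c_1$ is small, the first bound prevents it from reaching the boundary of the box. The second bound and (4.1) finish the proof. ∎

Let $\mathcal O$ be the set of $k\times n$ matrices $O$ with $OO^T=P$. Then $\sigma\mathcal O$ is the set of moment matrices of standard simplex partitions.

**Proposition 9.** *There is an absolute $C_1$ with the following property. If $v=\mathbb Ef$ satisfies $k\|v-v^*\|_\infty\le c_1$, then*
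$$\mathcal E(f):=W_1^*-W_1(f)+C_1\ell\,|v-v^*|^2\ \ge0,$$
*and*
$$\operatorname{dist}(Z,\sigma\mathcal O)^2\lesssim k\,\mathcal E(f),\qquad\sum_i(|z_i|-\sigma a)^2\lesssim\mathcal E(f).$$

*Proof.* Apply Theorem 3(b) to the shifted simplex partition with volumes $v$, taking $u_i=z_i$. This gives
$$\|Z\|^2\le I_{(z_i)}(v)\le\sqrt2\sum_{i<j}\lambda_{ij}(b)\,|z_i-z_j|.$$
Put $y_{ij}=|z_i-z_j|/(\sqrt2\sigma)$. Unindexed sums below run over $i<j$. Since $\|Z\|^2=\frac{2\sigma^2}k\sum y_{ij}^2$, the inequality says that $\sum y_{ij}^2\le\sum\omega_{ij}y_{ij}$. Using also the first claim of Lemma 8,
$$\begin{aligned}\sum(1-y_{ij}^2)-\sum(1-y_{ij})^2&=2\sum(y_{ij}-y_{ij}^2)\ \ge\ 2\sum(1-\omega_{ij})(y_{ij}-1)\\&\ge-\tfrac12\sum(1-y_{ij})^2-2\sum(1-\omega_{ij})^2 .\end{aligned}$$
Multiply by $2\sigma^2/k$ and use the second claim of Lemma 8. For a suitable $C_1$,
$$\frac{\sigma^2}k\sum(1-y_{ij})^2\le\mathcal E(f).$$

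For a standard Gaussian $G_1$ we have $|z_i|\le v_i\sqrt{2\ell}+\mathbb E(G_1-\sqrt{2\ell})_+\lesssim\sigma$. So $y_{ij}\lesssim1$. Let $M$ be the matrix with zero diagonal and off-diagonal entries $y_{ij}^2-1$. Then $\sigma^2\|M\|^2\lesssim k\mathcal E(f)$.

The Gram matrix $\Gamma=ZZ^T/\sigma^2$ satisfies $\Gamma-P=-PMP$. Polar decomposition gives
$$\operatorname{dist}(Z,\sigma\mathcal O)\le\sigma\|\Gamma^{1/2}-P\|\le\sigma\|\Gamma-P\|\le\sigma\|M\|.$$
Finally, $\Gamma_{ii}-a^2=\frac2k\sum_jM_{ij}-\frac1{k^2}\sum_{j,l}M_{jl}$. Hence $\sum_i(\Gamma_{ii}-a^2)^2\lesssim\|M\|^2/k$, which gives the last bound. ∎

In particular, for every $k$ the standard simplex uniquely maximizes $W_1$ among balanced partitions.

## 5. Two trace estimates

Let $R=C_0\sqrt\ell$ and $\tau=R^{-2}$, where $C_0\ge10$ will be fixed later. Until then, implied constants do not depend on $C_0$. Assume $0<|\rho|\le\tau/2$ and put $\kappa=\rho/\sqrt{1-\rho^2}$. Then $|\kappa|\le\tau$ and
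$$T_\rho f^*(x)=p(\kappa x_1,\dots,\kappa x_k).$$

For $\mathbb R^k$-valued functions, define
$$N(g)^2=\sum_j\big\langle|g_j|,T_\tau|g_j|\big\rangle,\qquad\mathcal B(g,h)=\sum_{d\ge1}\rho^{d-1}\langle g^{=d},h^{=d}\rangle,$$
and write $\mathcal B(g)=\mathcal B(g,g)$. Thus $S_\rho(f)=|\mathbb Ef|^2+\rho\mathcal B(f)$. Since $T_\tau$ has a positive kernel, $N$ is a norm, it is monotone in each $|g_j|$, and
$$\sum_{d\ge0}\tau^dW_d(g)\le N(g)^2,\qquad|\mathcal B(g,h)|\le R^2N(g)N(h),\qquad(\mathbb E\|g\|_1)^2\le kN(g)^2.\tag{5.1}$$

Let $Q=\{x:\max_{i\le k}|x_i|\le R\}$. For a $k$-partition $f$, put
$$g=(f-f^*)1_Q,\qquad g'=(f-f^*)1_{Q^c},$$
$$D=\mathbb E\,1_Q\sum_jf_j\,(X_\iota-X_j),\qquad D'=-\mathcal B(f^*,g')=\frac1\rho\,\mathbb E\,1_{Q^c}\sum_jf_j\,\big(T_\rho f^*_\iota-T_\rho f^*_j\big).$$

**Lemma 10.** *If $\mathbb Ef_j\le2/k$ for all $j$, then*
$$N(g)^2\lesssim RD/k,\qquad N(g')^2\lesssim k^7e^{-R^2/50}D'.$$

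*Proof.* We use three elementary facts. First, with $M_j=\max_{l\le k,\,l\ne j}x_l$, we have pointwise
$$\sum_j|f_j-f_j^*|\,|x_j-M_j|\le2\sum_jf_j\,(x_\iota-x_j).\tag{5.2}$$
Second, for $u:\mathbb R\to[0,1]$ and $M\in\mathbb R$,
$$\Big(\int u\,dt\Big)^2\le4\int u(t)\,|t-M|\,dt.\tag{5.3}$$
Third, fix $j$ and write $t=x_j$. For $u:\mathbb R^n\to[0,1]$ put $\bar u=\int u\,e^{\tau t^2/2}\varphi(t)\,dt$, a function of the other coordinates. The one-dimensional Mehler kernel is at most $2e^{\tau(t^2+t'^2)/2}$. Applying (H) in the other coordinates gives $\langle u,T_\tau u\rangle\le2\|\bar u\|_{4/3}^2$. By Hölder's inequality,
$$\bar u^2\le B_1B_2\quad\Longrightarrow\quad\langle u,T_\tau u\rangle\le2\|B_1\|_2\|B_2\|_1.\tag{5.4}$$

*Inside $Q$.* Put $D_j=\mathbb E|g_j||X_j-M_j|$, so that $\sum_j D_j\le2D$ by (5.2). Split $|g_j|=u+u'$, where $u$ is the part on $\{|t-M_j|\le1/R\}$.

On the support of $u$ we have $e^{\tau t^2/2}\lesssim1$ and $\varphi(t)\asymp\varphi(M_j)\lesssim R(1-\Phi(M_j))$. By (5.3),
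$$\bar u^2\lesssim R\,(1-\Phi(M_j))\int u\,|t-M_j|\,\varphi(t)\,dt .$$
The variable $1-\Phi(M_j)$ is the minimum of $k-1$ independent uniform variables, so its $L^2$ norm is $O(1/k)$. By (5.4), $\langle u,T_\tau u\rangle\lesssim RD_j/k$.

For the other part, $\mathbb Eu'\le\min(RD_j,3/k)$. Since $\tau\ell\le1$, (H) gives
$$\langle u',T_\tau u'\rangle\le(\mathbb Eu')^{2/(1+\tau)}\lesssim RD_j/k.$$
Summing over $j$ proves the first estimate.

*Outside $Q$.* Suppose $\|b\|_\infty\le\beta$. Restricting the integral for $\lambda_{ij}(b)$ to $0\le t-\beta-\sqrt{2\ell}\le1$ gives $\lambda_{ij}(b)\gtrsim k^{-6}e^{-12\beta^2}$. The function $p_i-p_j$ vanishes when $b_i=b_j$, and its derivative along $e_i-e_j$ is at least $4\lambda_{ij}$. Hence
$$\frac{p_i(b)-p_j(b)}{b_i-b_j}\gtrsim k^{-6}e^{-12\beta^2}.$$

Put $\theta=1/100$, so that $12\kappa^2\le\theta$. Let $K_j=\max_{l\le k,\,l\ne j}|x_l|$. For either sign of $\rho$, the last bound and (5.2) give
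$$\sum_j\mathbb E\,|g'_j|\,|X_j-M_j|\,e^{-\theta(X_j^2+K_j^2)}\lesssim k^6D'.\tag{5.5}$$

Now let $u=|g'_j|$. Apply (5.3) on each unit interval, and then Cauchy–Schwarz over the intervals. Since $3\theta+\tau<\frac12$, this yields
$$\Big(\int u\,e^{(\theta+\tau/2)t^2}\varphi\,dt\Big)^2\lesssim\int u\,|t-M_j|\,e^{-\theta t^2}\varphi\,dt.$$
On the support of $u$ we have $1\le e^{\theta(t^2+K_j^2-R^2)}$. Therefore
$$\bar u^2\lesssim e^{3\theta K_j^2-2\theta R^2}\int u\,|t-M_j|\,e^{-\theta(t^2+K_j^2)}\varphi\,dt .$$
Since $\|e^{3\theta K_j^2}\|_2\lesssim\sqrt k$, the second estimate follows from (5.4) and (5.5). ∎

## 6. Proof of Theorem 1

Let $\rho$ lie in one of the two ranges of Theorem 1. We will fix $C_0$ large and then $c$ small. In both ranges $|\rho|R^2\le cC_0^2$, so the assumption $|\rho|\le\tau/2$ will hold.

In Steps 1–4, assume that $v=\mathbb Ef$ satisfies
$$k\|v-v^*\|_\infty\le c_1/2.\tag{6.1}$$

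### Step 1. Alignment and truncation

Rotate $\mathbb R^n$ so that $Z^*$ is a point of $\sigma\mathcal O$ nearest to $Z$. Define $g,g',D,D'$ as in Section 5.

Let $\tilde f=f^*+g$, which equals $f$ on $Q$ and $f^*$ elsewhere. Denote its moment matrix by $\tilde Z$, with rows $\tilde z_i$. For large $C_0$ we have $\gamma(Q^c)\le2ke^{-R^2/2}\le c_1/(2k)$. So Proposition 9 applies to $\tilde f$. Put
$$\mathcal F=\mathcal E(\tilde f)+W_1(g').$$

By the choice of rotation, $\|\tilde Z-Z^*\|\le\operatorname{dist}(\tilde Z,\sigma\mathcal O)+2\|Z-\tilde Z\|$. Expanding the square also gives $W_1(\tilde f)=W_1^*-2\sigma D+W_1(g)$. Proposition 9 and Lemma 10 therefore yield
$$W_1(g)+\sigma D\lesssim k\mathcal F,\qquad N(g)^2\lesssim Rk\mathcal F.\tag{6.2}$$

### Step 2. The higher levels

We show that, for $\nu\in\{2,3\}$,
$$\Big|\sum_{d\ge\nu}\rho^{d-1}\big(W_d(\tilde f)-W_d^*\big)\Big|\lesssim|\rho|^{\nu-1}R^{2\nu+1}\frac Dk\lesssim C_0^{2\nu+1}\,k\,\ell^{\nu}\,|\rho|^{\nu-1}\,\mathcal F.\tag{6.3}$$

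Put $h=\sum_{d\ge\nu}\rho^d(f^*)^{=d}$. The sum in (6.3) equals
$$2\rho^{-1}\langle h,g\rangle+\sum_{d\ge\nu}\rho^{d-1}W_d(g).$$
By (5.1) and Lemma 10, the second term has absolute value at most $|\rho|^{\nu-1}R^{2\nu}N(g)^2\lesssim|\rho|^{\nu-1}R^{2\nu+1}D/k$.

For the first term, note that $\partial_lh_i(x)$ is the order-$\nu$ Taylor remainder, in $\rho$, of $\kappa\,(\partial_lp_i)(\kappa x)$. On $Q$ we have $|\kappa x_l|\le1/R$ for $l\le k$. By Lemma 7, for $1\le j\le\nu$ the $j$th $\kappa$-derivative of this function is at most
$$C\big(R^{2j-1}+|\kappa|R^{2j+1}\big)/k\lesssim R^{2\nu-1}/k.$$
Hence $|\partial_lh_i|\lesssim|\rho|^\nu R^{2\nu-1}/k$ on $Q$.

Exchanging $x_i$ and $x_j$ exchanges $h_i$ and $h_j$, and $Q$ is convex. So $|h_i-h_j|\lesssim|\rho|^\nu R^{2\nu-1}|x_i-x_j|/k$ on $Q$. Since $\langle h,g\rangle=\mathbb E1_Q\sum_jf_j(h_j-h_\iota)$, the first inequality of (6.3) follows. The second follows from (6.2).

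### Step 3. The second level

Estimate (6.3) with $\nu=2$ loses a factor $k$, so it does not reach $\rho=-\frac1{k-1}$. The following one-sided bound avoids that loss:
$$W_2(\tilde f)\ge W_2^*-CR^2\mathcal F.\tag{6.4}$$
To prove it, we test each cell in the direction of its own first moment.

*Choice of directions.* The $\tilde z_i$ sum to zero, so they lie in a subspace of dimension $k-1$. Let $\Pi$ be the orthogonal projection onto it. Choose $u_i$ in this subspace with $|u_i|=a$ and $\langle u_i,\tilde z_i\rangle=a|\tilde z_i|$, and put $\delta_i=u_i-e_i'$. Since $|\sigma u_i-\tilde z_i|\le|\sigma e_i'-\tilde z_i|$,
$$\sum_i|\delta_i|^2\le4W_1(g)/\sigma^2\lesssim k^3\mathcal F.\tag{6.5}$$

Given $X$, draw $J$ with law $\tilde f(X)$. Put $\xi=\langle u_J,X\rangle$ and $\xi_*=\langle e'_\iota,X\rangle$. Then $\mathbb E\xi_*=m$ and $\mathbb E\xi=a\sum_i|\tilde z_i|$. By Proposition 9,
$$2\sigma(m-\mathbb E\xi)=W_1^*-W_1(\tilde f)+\sum_i(|\tilde z_i|-\sigma a)^2\lesssim\mathcal F.\tag{6.6}$$

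*Comparison of second moments.* Let $\zeta\sim N(0,1/k)$ be independent of $(X,J)$. The variable $\xi_*+\zeta$ has the law of $\max_{i\le k}X_i$. By (M), applied to the vector $(\langle u_i,X\rangle+\zeta)_i$, it stochastically dominates $\xi+\zeta$.

Apply this domination to the nondecreasing function $6Rt-t^2+(t-3R)_+^2$. Put $\eta(t)=\mathbb E(t+\zeta-3R)_+^2$ and $\chi=\eta'(\xi_*)\ge0$. Since $\eta$ is convex,
$$\mathbb E\xi^2-\mathbb E\xi_*^2\ge-6R\,(m-\mathbb E\xi)+\mathbb E[\chi\,(\xi-\xi_*)].\tag{6.7}$$

We show that the last term is $O(\mathcal F)$. It equals
$$\mathbb E[\chi\,(X_J-X_\iota)]+\sum_j\langle\delta_j,\mathbb E\chi f^*_jX\rangle+\sum_j\langle\delta_j,\mathbb E\chi g_jX\rangle .$$
Put $\epsilon=e^{-R^2/2}$. We have $\chi\lesssim\epsilon+(\xi_*-2R)_+$. Hence $\chi\lesssim\epsilon$ on $Q$, and $\mathbb E\chi\xi_*\lesssim k\epsilon$. The three terms are bounded as follows.

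- The first is $O(\epsilon D)$, because $J=\iota$ outside $Q$.
- By permutation symmetry, $\mathbb E\chi f_j^*X=c'e_j'$ with $c'=\mathbb E\chi\xi_*/(k-1)\lesssim\epsilon$. Also $\langle\delta_j,e_j'\rangle=-|\delta_j|^2/2$. So the second is $O(\epsilon\sum_j|\delta_j|^2)$.
- By Cauchy–Schwarz and (5.1), the third is $O\big(\epsilon RN(g)(\sum_j|\delta_j|^2)^{1/2}\big)$.

By (6.2) and (6.5), the total is $O(\epsilon k^3R^2\mathcal F)$. This is $O(\mathcal F)$ because $R^2\ge100\ell$. With (6.6) and (6.7) we obtain
$$\mathbb E\xi^2-\mathbb E\xi_*^2\ge-CR\,\mathcal F/\sigma.\tag{6.8}$$

*From second moments to $W_2$.* The polynomials $q_i(x)=\langle u_i,x\rangle^2-|\Pi x|^2/k$ are traceless quadratic forms, so they have pure Hermite degree two. Direct computation gives
$$\sum_i\mathbb Eq_i^2=B:=\frac{2(k-1)(k-2)}k,\qquad\sum_i\mathbb E\tilde f_iq_i=\mathbb E\xi^2-a^2 .$$
By Cauchy–Schwarz, $W_2(\tilde f)\ge(\mathbb E\xi^2-a^2)^2/B$.

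For $f^*$ this bound is an equality. Indeed, by symmetry the quadratic part of $(f_i^*)^{=2}$ is a combination of $\langle e_i',x\rangle^2$ and $|Px|^2$, with coefficients independent of $i$. It is traceless because $f^*(X)$ is independent of $|PX|$. So $W_2^*=\mu^2/B$, where
$$\mu=\mathbb E\xi_*^2-a^2=\mathbb E\big(\max_{i\le k}X_i\big)^2-1\lesssim\ell .$$
Two integrations by parts give $\mu=\frac12k(k-1)(k-2)\int\varphi^3\Phi^{k-3}>0$. Therefore
$$W_2(\tilde f)-W_2^*\ge\frac{2\mu}B\big(\mathbb E\xi^2-\mathbb E\xi_*^2\big)\ge-C\frac{\ell R}{k\sigma}\mathcal F\ge-CR^2\mathcal F .$$
This proves (6.4).

### Step 4. Combining the estimates

For $\rho>0$, use (6.3) with $\nu=2$. For $\rho<0$, use (6.4) together with (6.3) for $\nu=3$. In the ranges of Theorem 1, with $c$ small in terms of $C_0$, both cases give
$$\mathcal B(\tilde f)-\mathcal B(f^*)\le W_1(\tilde f)-W_1^*+\mathcal F/2 .$$
By the definition of $\mathcal F$ and (5.1), the right side is at most
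$$-\mathcal F/2+2C_1\ell\,|v-v^*|^2+CR^2N(g')^2 .$$

It remains to restore the part outside $Q$. By (5.1) and (6.2),
$$\mathcal B(f)-\mathcal B(\tilde f)=-2D'+2\mathcal B(g,g')+\mathcal B(g')\le-2D'+\mathcal F/4+CkR^5N(g')^2 .$$
By Lemma 10, the terms containing $N(g')^2$ total at most $Ck^8R^5e^{-R^2/50}D'$. Fix $C_0$ so large that this is at most $D'$ for all $k\ge3$, and then take $c$ small. We conclude that
$$\mathcal B(f)-\mathcal B(f^*)\le-\mathcal F/4-D'+2C_1\ell\,|v-v^*|^2 .$$

By (5.1), (6.2) and Lemma 10, $(\mathbb E\|f-f^*\|_1)^2\lesssim k^3(\mathcal F+D')$. So there is an absolute $c_3>0$ such that, whenever (6.1) holds,
$$\mathcal B(f)-\mathcal B(f^*)\le-c_3k^{-3}\big(\mathbb E\|f-f^*\|_1\big)^2+2C_1\ell\,|v-v^*|^2.\tag{6.9}$$
Since
$$S_\rho(f)-S_\rho^*=|v-v^*|^2+\rho\big(\mathcal B(f)-\mathcal B(f^*)\big),\tag{6.10}$$
this proves every assertion of Theorem 1 about balanced partitions.

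### Step 5. Arbitrary volumes when $\rho<0$

For fixed $n$, the $k$-partitions form a weakly compact subset of $L^2$, and $T_\rho$ is a compact operator. So $S_\rho$ has a minimizer $f$. Relabel so that $v_1=\max_iv_i$ and $v_2=\min_iv_i$.

Transferring a small fraction of $f_1$ to $f_2$ cannot decrease $S_\rho$. Hence $\langle f_1,T_\rho f_1\rangle\le\langle f_1,T_\rho f_2\rangle$. By (H) and $v_1\ge1/k$, we have $\|T_{\sqrt\tau}f_i\|_2\le v_1^{1/(1+\tau)}\le ev_1$ for all $i$. Expanding in Hermite polynomials gives
$$|\langle f_i,T_\rho f_j\rangle-v_iv_j|\le e^2|\rho|R^2v_1^2 .$$
It follows that $v_1-v_2\le2e^2|\rho|R^2v_1$. Since $v_2\le1/k\le v_1$, condition (6.1) holds when $c$ is small.

Now (6.9) and (6.10) give
$$0\ge S_\rho(f)-S_\rho^*\ge\big(1-2C_1\ell|\rho|\big)|v-v^*|^2+c_3|\rho|k^{-3}\big(\mathbb E\|f-f^*\|_1\big)^2 .$$
For small $c$ the first coefficient is positive. So every minimizer is a standard simplex partition, and Theorem 1 is proved. ∎

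## 7. Proof of Corollary 2

Choose $k_0$ so that $\frac1{k-1}\le c\,(k\log^3k)^{-1/2}$ for all $k\ge k_0$. Then Theorem 1(a) covers every $\rho\in[-\frac1{k-1},0)$. The case $\rho=0$ is trivial.

The reductions proving [IM, Theorems 1.10 and 1.13] work at one correlation at a time, and they are used in this way in [H1]. At a fixed $\rho\in[-\frac1{k-1},0)$, the Gaussian inequality implies two statements.

1. For every $\varepsilon>0$, each $f:[k]^n\to\Delta_k$ with sufficiently small influences has noise stability at least $S_\rho^*-\varepsilon$. Here $S_\rho^*$ is the limiting stability of plurality.
2. Under the Unique Games Conjecture, it is NP-hard to distinguish Max-$k$-Cut instances of value at least $(1-\frac1k)(1-\rho)-\varepsilon$ from instances of value at most $1-S_\rho^*+\varepsilon$.

The first statement is the Plurality is Stablest conjecture at $\rho$.

For $\rho\ge0$, the Hermite expansion gives $S_\rho^*\le\frac1k+\rho(1-\frac1k)$. So the ratio defining $\alpha_k$ is at least $1$ there, and it equals $1$ at $\rho=0$. By continuity, $\alpha_k$ is the infimum over negative $\rho$. The second statement therefore gives the claimed hardness. ∎
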